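\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\newtheorem{mcor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\ind}{\mathrm{index}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lo}{\mathcal{L}^{1}}
\newcommand{\Pac}{P_{\mathrm{ac}}}
\newcommand{\Ps}{P_{\mathrm{s}}}

\title[Absolutely continuous spectrum and the Roe-Higson theorem]
{Absolutely continuous spectrum and the Roe-Higson index theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a hypersurface $N$ partition a complete Riemannian manifold. We prove that the index on $N$ is a current of the Dirac operator which is carried entirely by the absolutely continuous spectrum. The hypersurface may be noncompact and the coefficients may be random. It follows that the massless Dirac operator on $\R^{3}$, with an ergodic magnetic field of nonzero mean and a bounded ergodic potential of any strength, almost surely has absolutely continuous spectrum on the whole real line. The method also shows that an ergodic lattice operator in any dimension cannot have ballistic transport without absolutely continuous spectrum. Finally, on an open spin manifold of dimension $n \geq 3$, $n \not\equiv 2 \bmod 8$, the indices of compact partitioning hypersurfaces are the only obstruction to a complete metric with no absolutely continuous Dirac spectrum.
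\end{abstract}

\maketitle

\section*{Introduction}

Consider a complete Riemannian manifold $M$ which a compact hypersurface $N$ cuts into two pieces $M^{+}$ and $M^{-}$, and let $D$ be the Dirac operator of a Clifford bundle over $M$. The Cayley transform of $D$ defines a class in the $K_{1}$-group of the Roe algebra, and the partition defines a cyclic $1$-cocycle. The Roe-Higson index theorem \cite{Roe,Hig} identifies their pairing with the index of the Dirac operator $D_{N}^{+}$ on $N$. T. Seto \cite{Seto} found a counterpart in even dimensions, in which a Toeplitz operator takes the place of $D_{N}^{+}$. Versions for Hilbert module coefficients and for noncompact $N$ are given in \cite{Zad,HK}.

A nonzero index has two classical consequences. In the spin case the scalar curvature of $M$ is not uniformly positive, and obstructions of this kind are now known in great generality; see \cite{MWXYZ}. The other consequence is that the spectrum of $D$ is the whole real line. This says nothing about the nature of the spectrum. The line might be filled by eigenvalues, as the spectrum of a strongly disordered Schr\"odinger operator is.

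In this paper we prove an index theorem which sees the spectral type. We allow $N$ to be noncompact, and we allow $D = D_{\omega}$ to depend on a random parameter and to contain a potential. What we require is covariance under a group $\Gamma$ which acts cocompactly on $N$, and uniform bounds near $N$; see Definition \ref{dfn:random}. There is then a trace $\tau$ per unit area of $N$. Let $\chi$ be a smoothing of the characteristic function of $M^{+}$. The operator $J = i[D,\chi]$ is the current through $N$. Denote by $\Pac$ and $\Ps$ the projections to the absolutely continuous and the singular subspace of the individual operator $D_{\omega}$. Our result is the following.

\begin{mthm}[see Theorem \ref{thm:main}]
For every $f \in C_{c}^{\infty}(\R)$ one has
\[
\tau (f(D)\Pac J) = \frac{\ind_{\tau}(D_{N}^{+})}{2\pi}\int_{\R}f(\lambda)\,d\lambda ,
\qquad
\tau (f(D)\Ps J) = 0 .
\]
If the index is nonzero and the randomness is ergodic, then almost surely the absolutely continuous spectrum of $D_{\omega}$ has essential support $\R$.
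\end{mthm}

The theorem produces extended states in three dimensions at arbitrary disorder. Let $\sigma = (\sigma_{1},\sigma_{2},\sigma_{3})$ be the Pauli matrices.

\begin{mcor}[see Theorem \ref{thm:weyl}]
Let $B_{\omega} = \mathrm{curl}\,A_{\omega}$ be an ergodic magnetic field on $\R^{3}$, bounded with all derivatives, whose mean $\bar{B}$ is nonzero. Let $V_{\omega}$ be any bounded potential, jointly ergodic with $B_{\omega}$. Then almost surely
\[ \sigma \cdot (-i\nabla - A_{\omega}) + V_{\omega} \]
has absolutely continuous spectrum $\R$, and the density of its absolutely continuous states is at least $|\bar{B}|/4\pi^{2}$ at almost every energy. The Pauli operator $(-i\nabla - A_{\omega})^{2} - \sigma \cdot B_{\omega}$ has absolutely continuous spectrum $[0,\infty)$.
\end{mcor}

This includes a constant field, however weak, together with a bounded alloy-type potential with independent couplings, however strong. The constant $|\bar{B}|/4\pi^{2}$ is optimal. We do not claim that the spectrum is purely absolutely continuous, and our method says nothing when $\bar{B} = 0$.

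The second formula of the main theorem rests on a general principle which has nothing to do with Dirac operators. B. Simon \cite{Sim} proved that pure point spectrum excludes ballistic motion. For ergodic operators, the principle extends this to all singular spectrum.

\begin{mcor}[see Theorem \ref{thm:ball}]
Let $H_{\omega}$ be a bounded ergodic self-adjoint operator of finite range on $\Z^{d}$, where $d$ is arbitrary. Then its asymptotic velocity vanishes on the singular subspace. In particular, if $H_{\omega}$ has no absolutely continuous spectrum, then $\E \| \,|x|\, e^{-itH_{\omega}}\delta_{0} \|^{2} = o(t^{2})$.
\end{mcor}

For compact $N$ no hypothesis on the geometry is needed, and there is a converse. Denote by $\alpha (N) \in KO_{n-1}(\mathrm{pt})$ the real index of $N$.

\begin{mcor}[see Theorem \ref{thm:open}]
Let $M$ be a connected open spin manifold of dimension $n \geq 3$, $n \not\equiv 2 \bmod 8$. If $M$ is partitioned by a compact $N$ with $\alpha (N) \neq 0$, then the Dirac operator of every complete metric has absolutely continuous spectrum $\R$. Otherwise there is a complete metric whose Dirac operator has no absolutely continuous spectrum.
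\end{mcor}

Let us outline the proof. Firstly, the total current $f \mapsto \tau (f(D)J)$ is a multiple of the Lebesgue measure. Secondly, we identify the multiple by passing to $\R \times N$. If $\Gamma$ and the probability space are trivial, these two steps already force absolutely continuous spectrum. In the random case they only show that the \emph{averaged} spectral measure has an absolutely continuous part, which is also true of the Anderson model in its localized phase. The essential step is therefore the third one, Proposition \ref{prp:sing}. We write the current as an average over Cayley transforms centered near the spectrum. Each of them moves at most one unit of charge in each channel. This bound lets us truncate the Poisson integrals of the spectral measures before we take the expectation, and Fatou's theorem then applies to each $\omega$ separately.

The closest earlier results concern the ordinary trace, that is, transport along a one-dimensional edge. Asch, Bourget and Joye \cite{ABJ} showed that a unitary operator which has a trace class commutator with a projection, and nonzero index, has absolutely continuous spectrum. Bols and Werner \cite{BW} applied this to edges of Hall insulators, which had been studied by positive commutators in \cite{FGW}, and Bols and Cedzich \cite{BC} treated the $\Z_{2}$-index. The underlying relation between trace class commutators and absolute continuity goes back to Carey and Pincus \cite{CP} and to Voiculescu \cite{Voi}. A Kato-Rosenblum theorem in semifinite algebras was proved in \cite{LSSW}; we do not use it. Quantization of currents per unit area is familiar from \cite{KRS,PS}, where topological invariants are also used to rule out strong forms of localization. The value $\bar{B}/4\pi^{2}$ is that of the chiral magnetic effect \cite{NN}. To our knowledge, it was not known that such a current forces absolutely continuous spectrum for a random operator when the cross-section is infinite.

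\section{Preliminaries}

\subsection{Random Dirac operators on partitioned manifolds}

Let $M$ be a manifold of dimension $n$ without boundary. A partition of $M$ is a decomposition $M = M^{+} \cup M^{-}$ into closed subsets which are $n$-dimensional submanifolds with the common boundary $N = M^{+} \cap M^{-}$. We write $\Pi$ for the multiplication by the characteristic function of $M^{+}$.

Let a countable group $\Gamma$ act freely and properly on $M$, preserving $M^{\pm}$, with $N/\Gamma$ compact. Let $\Gamma$ also act on a standard probability space $(\Omega , \mathbb{P})$, preserving $\mathbb{P}$.

\begin{dfn}
\label{dfn:random}
Suppose that for each $\omega \in \Omega$ we are given a complete metric $g_{\omega}$, a Clifford bundle structure $S_{\omega}$ on a fixed Hermitian vector bundle, and a locally bounded measurable self-adjoint endomorphism $V_{\omega}$ of this bundle, all measurable in $\omega$. Let $D_{\omega}$ be the Dirac operator of $S_{\omega}$ plus $V_{\omega}$. We call $D = (D_{\omega})$ a random Dirac operator if the following hold.
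\begin{itemize}
\item[(a)] Each $\gamma \in \Gamma$ lifts, measurably in $\omega$, to an isomorphism $T_{\gamma , \omega}$ from $(g_{\omega}, S_{\omega}, V_{\omega})$ to $(g_{\gamma\omega}, S_{\gamma\omega}, V_{\gamma\omega})$. The product $T_{\gamma' , \gamma\omega}T_{\gamma , \omega}$ is a scalar multiple of $T_{\gamma'\gamma , \omega}$.
\item[(b)] There is an invariant open neighborhood $O$ of $N$, with $\overline{O}/\Gamma$ compact, with the following property. On each compact subset of $\overline{O}$ the metrics $g_{\omega}$ lie in a compact set of metrics for the $C^{\infty}$-topology, and $V_{\omega}$, the curvature of $S_{\omega}$ and each covariant derivative of this curvature are bounded uniformly in $\omega$.
\end{itemize}
\end{dfn}

If $\Gamma$ and $\Omega$ are trivial, then $N$ is compact and both conditions are automatic. By completeness, $D_{\omega}$ is essentially self-adjoint on $\mathcal{H}_{\omega} = L^{2}(S_{\omega})$, and $e^{itD_{\omega}}$ has unit propagation speed.

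A \emph{cutoff} is an invariant smooth function $\varphi : M \to [0,1]$ supported in $O$. A \emph{switch} is a covariant measurable family of smooth functions $\chi_{\omega} : M \to [0,1]$, with uniformly bounded gradient, such that $\chi - \Pi$ is supported in the set $\{\varphi = 1\}$ for some cutoff $\varphi$.

\subsection{The trace}
\label{sub:trace}

Denote by $\M$ the von Neumann algebra of essentially bounded measurable families $X = (X_{\omega})$ of operators on $\mathcal{H}_{\omega}$ with $T_{\gamma,\omega}X_{\omega}T_{\gamma,\omega}^{\ast} = X_{\gamma\omega}$. Take a Borel fundamental domain $F$ for $\Gamma$ and a measurable orthonormal basis $e_{1}, e_{2}, \dots$ of the subspace of sections supported in $F$. For $X \geq 0$ set
\[ \tau (X) = \E \sum_{j} \langle X e_{j}, e_{j} \rangle . \]
The translates of the $e_{j}$ form an orthonormal basis of $\mathcal{H}_{\omega}$, and covariance gives $\tau (X^{\ast}X) = \tau (XX^{\ast})$. Thus $\tau$ is a faithful normal trace, independent of $F$; see \cite{Con,LPV}. Let $E_{k} \in \M$ be the projection to the span of all translates of $e_{1}, \dots , e_{k}$. Then $\tau (E_{k}) = k$ and $E_{k} \uparrow 1$, so $\tau$ is semifinite.

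Set $\| X \|_{p} = \tau (|X|^{p})^{1/p}$ and $\mathcal{L}^{p} = \{ X \in \M \,;\, \| X \|_{p} < \infty \}$. We use H\"older's inequality and the generalized singular values $\mu_{t}(X)$ as in \cite{FK}. Nothing in this subsection requires $M$ to be a manifold; it may also be a countable set.

\subsection{Spectral types}

The projections $\Pac$ and $\Ps = 1 - \Pac$ of $D_{\omega}$ are measurable in $\omega$ (see \cite{CL}) and covariant. Hence they belong to $\M$. For each $\omega$ they are spectral projections of $D_{\omega}$, so they commute with every $X \in \M$ which commutes with $D$.

Let $\Sigma_{\omega}$ be the set of $\lambda \in \R$ at which the spectral measure of at least one translate of some $e_{j}$ has a finite positive derivative. This is an essential support of the absolutely continuous spectrum of $D_{\omega}$. It is jointly measurable in $(\omega,\lambda)$, and $\Sigma_{\gamma\omega} = \Sigma_{\omega}$. We say that the absolutely continuous spectrum is \emph{full} if $\R \setminus \Sigma_{\omega}$ has Lebesgue measure zero.

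\subsection{Operators of trace class}

By the Weitzenb\"ock formula and condition (b), there is a constant $C$ such that
\begin{equation}
\label{eq:ell}
\| \nabla \psi \| \leq C ( \| D_{\omega}\psi \| + \| \psi \| )
\end{equation}
for all $\omega$ and all $\psi$ in the domain with support in $O$. For a switch $\chi$ set $J = i[D,\chi] \in \M$. We shall use Duhamel's formula
\begin{equation}
\label{eq:duh}
[e^{itD},\chi] = \int_{0}^{t} e^{isD}Je^{i(t-s)D}\,ds .
\end{equation}

\begin{lem}
\label{lem:trace}
Let $h$ be a Schwartz function, $\varphi$ a cutoff and $\chi$ a switch.
\begin{itemize}
\item[(i)] One has $\varphi h(D) \in \Lo$ and $h(D)\varphi \in \Lo$.
\item[(ii)] The commutators $[h(D),\chi]$ and $[h(D),\Pi]$ belong to $\Lo$ and have trace zero.
\end{itemize}
\end{lem}

\begin{proof}
Set $p = n+1$, and let $R$ denote either of $(D \pm i)^{-1}$. We first show $\varphi R \in \mathcal{L}^{p}$. By a partition of unity we may assume that $\varphi$ is supported in the union of the translates of one small ball, and that these are disjoint. Let $K \in \M$ be the direct sum over these balls of the operators $(1 + \nabla^{\ast}\nabla)^{-1/2}$ with Dirichlet conditions. In a radial gauge the connections are uniformly bounded, so Weyl's estimate is uniform in $\omega$ and $K \in \mathcal{L}^{p}$. By (\ref{eq:ell}), $K^{-1}\varphi R$ is bounded. This proves the claim.

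Take cutoffs $\varphi'$ and $\varphi''$ with $\varphi' = 1$ on the support of $\varphi$ and $\varphi'' = 1$ on the support of $\varphi'$. Then
\[
\varphi R^{k} = (\varphi R)(\varphi' R^{k-1}) + (\varphi R)[D,\varphi'](\varphi''R^{k-1})R .
\]
By induction and H\"older's inequality, $\varphi R^{k} \in \mathcal{L}^{p/k}$ for $k \leq p$. This implies (i).

In particular $JR^{p}$ and $R^{p}J$ lie in $\Lo$. The commutator $[R^{2p},\chi]$ is a linear combination of terms $R^{a}JR^{b}$ with $a + b = 2p+1$, so it lies in $\Lo$. Write $h(D) = R^{2p}h_{1}(D)R^{2p}$ with $h_{1}$ Schwartz. By (\ref{eq:duh}) and Fourier inversion, $R^{2p}[h_{1}(D),\chi]R^{2p} \in \Lo$. The Leibniz rule now gives $[h(D),\chi] \in \Lo$.

Set $a = \chi - \Pi$ and choose $\varphi$ with $a = a\varphi$. By (i), $ah(D)$ and $h(D)a$ lie in $\Lo$, and both have the trace $\tau (ah(D)\varphi)$. Hence $[h(D),\Pi] \in \Lo$, and it has the same trace as $[h(D),\chi]$. This trace is zero because $[h(D),\Pi]$ is off-diagonal with respect to $\Pi$.
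\end{proof}

\subsection{Pairing with the Roe cocycle}

For a unitary $w \in \M$ with $[\Pi , w] \in \Lo$, set
\[ \kappa (w) = \tau (w^{\ast}\Pi w - \Pi). \]
When $\Gamma$ and $\Omega$ are trivial, $\kappa (w)$ is up to sign the Fredholm index of $\Pi w \Pi$. It is then a constant multiple of the pairing of $w$ with the Roe cocycle; see \cite[Section 1]{Seto}.

\begin{lem}
\label{lem:kappa}
The number $\kappa$ is constant along norm continuous paths of such unitaries.
\end{lem}

\begin{proof}
Since $\kappa (ww') = \kappa (w) + \kappa (w')$, it is enough to show $\kappa (w) = 0$ when $x = 1 - w$ has norm less than one. In that case
\[
\kappa (w) = \tau (w^{-1}[\Pi , w]) = -\sum_{k \geq 0}\tau (x^{k}[\Pi , x]) = -\sum_{k \geq 0}\frac{\tau ([\Pi , x^{k+1}])}{k+1} = 0,
\]
because each of the last commutators is off-diagonal.
\end{proof}

\section{Main theorem}

\subsection{The operator on $N$}

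Let $\nu$ be the unit normal of $N$ which points into $M^{+}$, and let $c$ be the Clifford action. The involution $\epsilon = ic(\nu)$ anticommutes with the action of $TN$, and $S_{\omega}|_{N}$ is a Clifford bundle graded by $\epsilon$. Denote its Dirac operator by $D_{N}$. The construction of Subsection \ref{sub:trace} gives a trace $\tau_{N}$ for covariant operators on $N$. Set
\[
\ind_{\tau}(D_{N}^{+}) = \tau_{N}\bigl(\epsilon\, 1_{\{0\}}(D_{N})\bigr).
\]
We recall the index theorem of Atiyah and Connes \cite{Ati,Con}. For each $t > 0$ this number equals $\tau_{N}(\epsilon e^{-tD_{N}^{2}})$, and it is the expectation of the integral of the Atiyah-Singer index density over a fundamental domain in $N$.

\subsection{The index theorem}

\begin{thm}
\label{thm:main}
Let $D$ be a random Dirac operator, $\chi$ a switch, $J = i[D,\chi]$ and $f \in C_{c}^{\infty}(\R)$.
\begin{itemize}
\item[(i)] If $X \in \M$ commutes with $D$, then $\tau (Xf(D)\Ps J) = 0$.
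\item[(ii)] One has
\[ \tau (f(D)\Pac J) = \frac{\ind_{\tau}(D_{N}^{+})}{2\pi}\int_{\R}f(\lambda)\,d\lambda . \]
\item[(iii)] Assume $\ind_{\tau}(D_{N}^{+}) \neq 0$. Then $\mathbb{P}(\lambda \in \Sigma_{\omega}) > 0$ for almost every $\lambda$. If $\Gamma$ acts ergodically on $\Omega$, the absolutely continuous spectrum of $D_{\omega}$ is almost surely full.
\end{itemize}
\end{thm}

Sections \ref{sec:sing} and \ref{sec:calc} contain the proof. The corollaries of the introduction are proved in Sections \ref{sec:erg} and \ref{sec:cpt}.

\section{Currents and the singular spectrum}
\label{sec:sing}

In this section we use only the algebra $\M$ and its trace. Let $w \in \M$ be unitary and let $Y \in \M$ satisfy $0 \leq Y \leq 1$. Set $C = w^{\ast}Yw - Y$. For $z = re^{i\theta}$ with $r < 1$, define
\[
W_{z} = (w - z)(1 - \bar{z}w)^{-1}, \qquad G_{z} = \sqrt{1 - r^{2}}\,(1 - \bar{z}w)^{-1}.
\]
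The operator $W_{z}$ is unitary, and $G_{z}G_{z}^{\ast}$ is the Poisson kernel at $z$ evaluated at $w$. Expanding the products, one finds
\[
(w-z)^{\ast}Y(w-z) - (1 - \bar{z}w)^{\ast}Y(1 - \bar{z}w) = (1 - r^{2})C .
\]
Therefore
\begin{equation}
\label{eq:moeb}
G_{z}^{\ast}CG_{z} = W_{z}^{\ast}YW_{z} - Y, \qquad \| G_{z}^{\ast}CG_{z} \| \leq 1 .
\end{equation}
The point is that this bound is uniform, although $\| G_{z} \|$ may blow up as $r \to 1$.

\begin{prp}
\label{prp:sing}
Assume $C \in \Lo$. Let $Q \in \M$ be a projection which commutes with $w$, such that for almost every $\omega$ the restriction of $w_{\omega}$ to the range of $Q_{\omega}$ has purely singular spectrum. Then
\[ \tau (XQC) = 0 \]
for every $X \in \M$ which commutes with $w$ and $Q$.
\end{prp}

\begin{proof}
Denote by $\mathbb{A}_{r}$ the average over the circle $|z| = r$. We have $\mathbb{A}_{r}(G_{z}G_{z}^{\ast}) = 1$. Splitting a self-adjoint $Z \in \Lo$ into its positive and negative parts, we obtain
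\begin{equation}
\label{eq:avg}
\mathbb{A}_{r}\| G_{z}^{\ast}ZG_{z} \|_{1} \leq \| Z \|_{1}.
\end{equation}
Set $Z_{z} = QG_{z}^{\ast}CG_{z}Q$. Since $X$, $Q$ and $G_{z}$ commute, $\tau (XQC) = \mathbb{A}_{r}\tau (XZ_{z})$ for each $r$. So it suffices to prove
\begin{equation}
\label{eq:goal}
\lim_{r \to 1}\mathbb{A}_{r}\| Z_{z} \|_{1} = 0 .
\end{equation}

Fix $k$, and set $b_{z} = E_{k}G_{z}Q$ and $S_{z} = b_{z}^{\ast}Cb_{z}$. By (\ref{eq:avg}),
\begin{equation}
\label{eq:tail}
\mathbb{A}_{r}\| Z_{z} - S_{z} \|_{1} \leq \delta_{k}, \qquad \delta_{k} = \| C - E_{k}CE_{k} \|_{1}.
\end{equation}
We have $\delta_{k} \to 0$ because $C \in \Lo$ and $E_{k} \uparrow 1$. We estimate the large and the small spectral values of $S_{z}$ separately.

Firstly, let $e$ be the spectral projection of $|S_{z}|$ for $(1,\infty)$, and set $v = \mathrm{sgn}(S_{z})e$. By (\ref{eq:moeb}) we have $\| Z_{z} \| \leq 1$, so that $|\tau (vZ_{z})| \leq \tau (e)$. Hence
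\[
\tau ((|S_{z}| - 1)_{+}) = \tau (vS_{z}) - \tau (e) \leq \tau (v(S_{z} - Z_{z})) \leq \| S_{z} - Z_{z} \|_{1}.
\]
It follows that
\begin{equation}
\label{eq:split}
\| Z_{z} \|_{1} \leq \tau (\min (|S_{z}|,1)) + 2\| S_{z} - Z_{z} \|_{1}.
\end{equation}

Secondly, $\| C \| \leq 1$ gives $-b_{z}^{\ast}b_{z} \leq S_{z} \leq b_{z}^{\ast}b_{z}$. The positive and negative parts of $S_{z}$ therefore satisfy $\mu_{t}((S_{z})_{\pm}) \leq \mu_{t}(b_{z}^{\ast}b_{z}) = \mu_{t}(b_{z}b_{z}^{\ast})$. The operator $b_{z}b_{z}^{\ast}$ is supported under $E_{k}$. We apply Jensen's inequality to the concave function $\min (\cdot , 1)$ and the spectral measure of $b_{z}b_{z}^{\ast}$ in each vector $e_{j}$. This yields
\begin{equation}
\label{eq:jensen}
\begin{split}
\tau (\min (|S_{z}|,1)) &\leq 2\,\E \sum_{j=1}^{k}\langle \min (b_{z}b_{z}^{\ast},1)e_{j},e_{j}\rangle \\
&\leq 2\,\E \sum_{j=1}^{k}\min \bigl( \| G_{z}^{\ast}Qe_{j} \|^{2}, 1 \bigr).
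\end{split}
\end{equation}

Finally, for fixed $\omega$ the number $\| G_{z}^{\ast}Qe_{j} \|^{2}$ is the Poisson integral at $z$ of the spectral measure of $w_{\omega}$ in the vector $Q_{\omega}e_{j}$. This measure is singular. By Fatou's theorem the Poisson integral tends to zero as $r \to 1$ for almost every $\theta$. Each term in the last line of (\ref{eq:jensen}) is at most one, so dominated convergence in $(\omega,\theta)$ shows that $\mathbb{A}_{r}\tau (\min (|S_{z}|,1)) \to 0$. Together with (\ref{eq:tail}) and (\ref{eq:split}), this gives
\[ \limsup_{r \to 1}\mathbb{A}_{r}\| Z_{z} \|_{1} \leq 2\delta_{k}. \]
Letting $k \to \infty$, we get (\ref{eq:goal}).
\end{proof}

\section{Calculation of the current}
\label{sec:calc}

\subsection{The current is a multiple of the Lebesgue measure}

Set
\[
q(x) = \frac{1}{\sqrt{\pi}}\int_{-\infty}^{x}e^{-y^{2}}dy, \qquad u = e^{-2\pi i q(D)}.
\]
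The function $e^{-2\pi i q}$ is a diffeomorphism from $\R$ to the circle minus the point $1$. Hence $u_{\omega}$ and $D_{\omega}$ have the same singular subspace. Since $e^{-2\pi iq} - 1$ is a Schwartz function, $\kappa (u)$ is defined by Lemma \ref{lem:trace}.

\begin{prp}
\label{prp:leb}
If $X \in \M$ commutes with $D$, then
\begin{equation}
\label{eq:Cu}
\tau (X(u^{\ast}\chi u - \chi)) = 2\pi\,\tau (Xq'(D)J).
\end{equation}
Moreover, for every Schwartz function $f$,
\begin{equation}
\label{eq:leb}
\tau (f(D)J) = \frac{\kappa (u)}{2\pi}\int_{\R}f(\lambda)\,d\lambda .
\end{equation}
\end{prp}

\begin{proof}
Let $h(x) = \int \hat{h}(t)e^{itx}dt$ be a Schwartz function and let $a \in C_{c}^{\infty}(\R)$. Then $a(D)J \in \Lo$. By (\ref{eq:duh}) and the trace property,
\[
\tau (Xa(D)[h(D),\chi]) = \int t\,\hat{h}(t)\,\tau (Xa(D)e^{itD}J)\,dt = -i\,\tau (Xa(D)h'(D)J).
\]
Both $[h(D),\chi]$ and $h'(D)J$ lie in $\Lo$, so we may let $a$ increase to $1$. We obtain
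\begin{equation}
\label{eq:der}
\tau (X[h(D),\chi]) = -i\,\tau (Xh'(D)J).
\end{equation}
Now $u^{\ast}\chi u - \chi = -u^{\ast}[u,\chi]$. Thus (\ref{eq:der}), with $Xu^{\ast}$ in place of $X$ and $h = e^{-2\pi iq} - 1$, gives (\ref{eq:Cu}).

By Lemma \ref{lem:trace} and the trace property,
\[ \tau (u^{\ast}[\chi - \Pi , u - 1]) = \tau ([\chi - \Pi , 1 - u^{\ast}]) = 0 . \]
Hence $\kappa (u) = \tau (u^{\ast}\chi u - \chi) = 2\pi\tau (q'(D)J)$. For a general $f$, the function $f - (\int f)\,q'$ is the derivative of a Schwartz function $h$. By (\ref{eq:der}) and Lemma \ref{lem:trace} (ii), $\tau (h'(D)J) = 0$. This proves (\ref{eq:leb}).
\end{proof}

\subsection{The case for $\R \times N$}
\label{sub:cyl}

Let $D = -i\epsilon\,\partial_{t} + D_{N}$ on the product $\R \times N$, and let $\chi$ depend only on $t$. Then $J = \chi'(t)\epsilon$ and $D^{2} = -\partial_{t}^{2} + D_{N}^{2}$. The kernel of $e^{\partial_{t}^{2}}$ has the value $(4\pi)^{-1/2}$ on the diagonal, and $\int \chi' = 1$. So we have
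\[
\kappa (u) = 2\sqrt{\pi}\,\tau (e^{-D^{2}}J) = \tau_{N}(\epsilon e^{-D_{N}^{2}}) = \ind_{\tau}(D_{N}^{+}).
\]

\subsection{The general case}
\label{sub:gen}

\begin{prp}
\label{prp:index}
For every random Dirac operator, $\kappa (u) = \ind_{\tau}(D_{N}^{+})$.
\end{prp}

\begin{proof}
Let $t$ be the signed $g_{\omega}$-distance to $N$. By condition (b) there is $\delta > 0$, independent of $\omega$, such that the normal exponential map identifies $\{ |t| < \delta \}$ with $(-\delta,\delta) \times N$, inside a fixed closed invariant subset of $O$. We trivialize the bundle by parallel transport along normal geodesics, and multiply sections by the square root of the Jacobian. These operations are covariant. On the collar they give
\[ D = -i\epsilon\,\partial_{t} + D_{N} + L . \]
Here $L$ is a symmetric first order operator which differentiates only along $N$. Its leading coefficients are $O(|t|)$, and its term of order zero, which includes $V$, is uniformly bounded.

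Take $\rho \in C_{c}^{\infty}((-\delta,\delta);[0,1])$ with $\rho = 1$ on $[-\delta/2,\delta/2]$, and set
\[ D_{s} = D - s\rho (t)L, \qquad s \in [0,1]. \]
By (\ref{eq:ell}), the $D$-bound of $\rho L$ is $O(\delta)$. For small $\delta$ the operators $D_{s}$ are thus self-adjoint, continuous in $s$ in the norm resolvent sense uniformly in $\omega$, and they satisfy (\ref{eq:ell}) with another constant. The proofs of Lemma \ref{lem:trace} and Proposition \ref{prp:leb} used only this estimate and the boundedness of the symbol, so they apply to $D_{s}$. By Lemma \ref{lem:kappa}, $\kappa (e^{-2\pi iq(D_{s})})$ does not depend on $s$.

The operator $D_{1}$ is the product operator on $\{ |t| \leq \delta/2 \}$. Choose a switch $\chi (t)$ with $\chi'$ supported in $(-\delta/4,\delta/4)$. Choose a Schwartz function $f$ with $\int f = 1$ and $\hat{f}$ supported in $(-\delta/4,\delta/4)$. By finite propagation speed, $\tau (f(D_{1})J)$ is the same as on $\R \times N$. The proposition follows from (\ref{eq:leb}) and Subsection \ref{sub:cyl}.
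\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prp:sing} with $w = u$, $Y = \chi$ and $Q = \Ps$, and with $X\,(f/q')(D)$ in place of $X$. By (\ref{eq:Cu}) the conclusion is (i). Subtracting (i) with $X = 1$ from (\ref{eq:leb}), and using Proposition \ref{prp:index}, we get (ii).

Take a cutoff $\varphi$ with $\varphi J = J$. For $f \geq 0$, part (ii) gives
\[
\frac{|\ind_{\tau}(D_{N}^{+})|}{2\pi}\int f \leq \| J \|\,\tau (\varphi f(D)\Pac \varphi) = \| J \| \int f(\lambda)\,\E \sum_{j}m_{j}(\omega,\lambda)\,d\lambda ,
\]
where $m_{j}(\omega,\cdot)$ is the density of the absolutely continuous part of the spectral measure of $\varphi e_{j}$. If the index is nonzero, then $\E \sum_{j}m_{j}(\omega,\lambda) > 0$ for almost every $\lambda$. Each $m_{j}(\omega,\cdot)$ vanishes almost everywhere outside $\Sigma_{\omega}$. Hence $\mathbb{P}(\lambda \in \Sigma_{\omega}) > 0$ for almost every $\lambda$. This event is invariant, so in the ergodic case it has probability one. Fubini's theorem completes the proof.
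\end{proof}

\section{Ergodic and periodic operators}
\label{sec:erg}

\subsection{The case for $\R^{3}$}

Let $\Z^{3}$ act ergodically on $(\Omega,\mathbb{P})$. A measurable random field $\Phi$ is stationary if $\Phi_{\gamma\omega}(x) = \Phi_{\omega}(x - \gamma)$. Let $B$ be a stationary smooth divergence free vector field, such that $B$ and each of its derivatives are bounded uniformly in $x$ and $\omega$. Set $\bar{B} = \E \int_{[0,1]^{3}}B$. Let $V$ be a bounded stationary field of Hermitian $2 \times 2$ matrices. Choose $A_{\omega}$ with $\mathrm{curl}\,A_{\omega} = B_{\omega}$, for instance in the radial gauge, and set
\[ D_{\omega} = \sigma \cdot (-i\nabla - A_{\omega}) + V_{\omega}. \]
The massless Dirac operator in an electromagnetic field is the direct sum of two operators of this form, one of them with the opposite sign.

The potentials $A_{\gamma\omega}$ and $A_{\omega}(\cdot - \gamma)$ differ by the gradient of a function, which is unique up to a constant. This defines magnetic translations $T_{\gamma,\omega}$ as in Definition \ref{dfn:random} (a). Denote by $\mathcal{T}$ the trace of Subsection \ref{sub:trace} for the whole group $\Z^{3}$. It is the trace per unit volume.

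\begin{thm}
\label{thm:weyl}
For $f \in C_{c}^{\infty}(\R)$ and $j = 1,2,3$, one has
\begin{equation}
\label{eq:cme}
\mathcal{T}(f(D)\Pac\,\sigma_{j}) = \frac{\bar{B}_{j}}{4\pi^{2}}\int_{\R}f(\lambda)\,d\lambda .
\end{equation}
Consequently, for each bounded interval $I$,
\begin{equation}
\label{eq:dos}
\mathcal{T}(1_{I}(D)\Pac) \geq \frac{|\bar{B}|}{4\pi^{2}}\,|I| .
\end{equation}
If $\bar{B} \neq 0$, then almost surely $D_{\omega}$ has full absolutely continuous spectrum, and the absolutely continuous spectrum of $(-i\nabla - A_{\omega})^{2} - \sigma \cdot B_{\omega}$ has essential support $[0,\infty)$.
\end{thm}

\begin{proof}
By cyclic symmetry we may take $j = 3$. Partition $\R^{3}$ by $N = \{ x_{3} = 0 \}$, and set $\Gamma = \Z^{2}$ and $O = \{ |x_{3}| < 3 \}$. Then $D$ is a random Dirac operator and $\epsilon = \sigma_{3}$. The square of $D_{N}$ is the planar magnetic Laplacian minus $\sigma_{3}B_{3}$, so the index density is $B_{3}/2\pi$. Since $B$ is stationary and divergence free, its expected flux through $[0,1]^{2} \times \{ x_{3} \}$ is independent of $x_{3}$. Hence $\ind_{\tau}(D_{N}^{+}) = \bar{B}_{3}/2\pi$.

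Choose a switch $\chi (x_{3})$ with $\chi'$ supported in $[-1,1]$ and $\sum_{k \in \Z}\chi'(x_{3} + k) = 1$. Then $J = \chi'\sigma_{3}$. The operator $f(D)\Pac$ is covariant under all of $\Z^{3}$. Cutting the column $[0,1)^{2} \times \R$ into unit cubes and translating them to $[0,1)^{3}$, we get
\[ \tau (f(D)\Pac J) = \mathcal{T}(f(D)\Pac\,\sigma_{3}). \]
So (\ref{eq:cme}) is Theorem \ref{thm:main} (ii). It implies (\ref{eq:dos}), because $\| v \cdot \sigma \| = 1$ for a unit vector $v$.

Assume $\bar{B}_{j} \neq 0$ for some $j$. We may define $\Sigma_{\omega}$ by a basis which is covariant under $\Z^{3}$; this changes it only by a null set. The event $\lambda \in \Sigma_{\omega}$ is then $\Z^{3}$-invariant, and it has positive probability for almost every $\lambda$ by Theorem \ref{thm:main} (iii). Ergodicity shows that the absolutely continuous spectrum is almost surely full. The Pauli operator is $D_{\omega}^{2}$ for $V = 0$, which gives the last assertion.
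\end{proof}

\begin{rmk}
Let $B$ be constant and $V = 0$. In the interval $|\lambda| < \sqrt{2|B|}$ only the lowest Landau level contributes, with $|B|/2\pi$ channels per unit area, each of unit speed. Equality then holds in (\ref{eq:dos}) for all subintervals $I$.
\end{rmk}

\subsection{Ballistic transport}

Let $\Z^{d}$ act on $(\Omega,\mathbb{P})$, preserving $\mathbb{P}$. Let $H = (H_{\omega})$ be a measurable covariant family of self-adjoint operators on $\ell^{2}(\Z^{d}) \otimes \mathbb{C}^{l}$, of uniformly bounded norm and range. Denote by $\mathcal{T}$ the trace per site, and by $\Ps$ the singular projection of $H_{\omega}$. The velocity and its time average are
\[
J_{j} = i[H,x_{j}], \qquad v_{j}(t) = \frac{1}{t}\int_{0}^{t}e^{isH}J_{j}e^{-isH}ds = \frac{e^{itH}x_{j}e^{-itH} - x_{j}}{t}.
\]
By the mean ergodic theorem in $L^{2}(\mathcal{T})$, the operators $v_{j}(t)$ converge to a bounded self-adjoint covariant operator $v_{j}$ which commutes with $H$. It is called the asymptotic velocity.

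\begin{thm}
\label{thm:ball}
One has $v_{j}\Ps = 0$ for $j = 1, \dots , d$. If $H_{\omega}$ almost surely has no absolutely continuous spectrum, then
\[ \E \| \,|x|\, e^{-itH_{\omega}}\delta_{0} \|^{2} = o(t^{2}) \]
for each vector $\delta_{0}$ supported at the origin.
\end{thm}

\begin{proof}
Let $\Pi_{k}$ be the characteristic function of $\{ x_{j} \geq k \}$. Let $\tau$ be the trace for the subgroup $\Gamma = \Z^{d-1}$ which preserves $x_{j}$. The operator $i[H,\Pi_{0}]$ is supported in a slab, so it lies in $\Lo$. We have $J_{j} = \sum_{k}i[H,\Pi_{k}]$. Translating the terms, we obtain
\[ \mathcal{T}(XJ_{j}) = \tau (X\,i[H,\Pi_{0}]) \]
for every bounded $\Z^{d}$-covariant $X$.

Take $a > 0$ with $a\| H \| < \pi$, and set $w = e^{-iaH}$. It has the same singular subspace as $H$, and
\[
C = w^{\ast}\Pi_{0}w - \Pi_{0} = \int_{0}^{a}e^{isH}\,i[H,\Pi_{0}]\,e^{-isH}ds \in \Lo .
\]
Since $v_{j}\Ps$ commutes with $H$, Proposition \ref{prp:sing} gives
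\[
\mathcal{T}(v_{j}^{2}\Ps) = \mathcal{T}(v_{j}\Ps J_{j}) = a^{-1}\tau (v_{j}\Ps C) = 0 .
\]
As $\mathcal{T}$ is faithful, $v_{j}\Ps = 0$. The last assertion follows from the identity $\| x_{j}e^{-itH}\delta_{0} \| = t\| v_{j}(t)\delta_{0} \|$.
\end{proof}

\subsection{Differential forms}

We record a consequence which involves neither spinors nor randomness.

\begin{cor}
Let $M$ be an oriented partitioned manifold of dimension $4k+1$. Let $\Gamma$ act as in Section 1, preserving the orientation, and assume that the signature of $N/\Gamma$ is nonzero. Then for every complete $\Gamma$-invariant metric, the absolutely continuous spectrum of the Laplacian on $2k$-forms has essential support $[0,\infty)$.
\end{cor}

\begin{proof}
Let $D$ be the odd signature operator on forms of even degree, and let $\Omega$ be a point. Then $D^{2}$ is the Laplacian, and $\ind_{\tau}(D_{N}^{+})$ is the signature of $N/\Gamma$ up to sign. For even $f$, the operator $f(D)\Pac$ preserves degrees. The operator $J$ maps degree $2p$ to degrees $4k - 2p$ and $4k + 2 - 2p$. So only the degree $2k$ contributes to the trace in Theorem \ref{thm:main} (ii). Now repeat the proof of part (iii) in this degree.
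\end{proof}

The corollary applies to every complete metric on $\R \times \mathbb{C}P^{2k}$. It also applies to the universal cover of a closed oriented Riemannian manifold $X^{4k+1}$ such that $\langle L(X) \cup a , [X] \rangle \neq 0$ for some $a \in H^{1}(X;\Z)$. In that case we may assume that $a$ is primitive, and we take $\Gamma = \ker a$.

\section{The case for a compact hypersurface}
\label{sec:cpt}

From now on $\Gamma$ and $\Omega$ are trivial, and $\tau$ is the ordinary trace.

\subsection{Multiplicity}

The inequality $|\kappa (w)| \leq m(\theta)$ below is due to \cite{ABJ}. We derive it from (\ref{eq:moeb}), in a form which also detects the $\Z_{2}$-index.

\begin{prp}
\label{prp:mult}
Let $w$ be unitary with $C = w^{\ast}\Pi w - \Pi$ of trace class. Let $m(\theta)$ be the multiplicity of the absolutely continuous spectrum of $w$ at $e^{i\theta}$. Then for almost every $\theta$,
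\[
|\kappa (w)| \leq \limsup_{r \to 1}\| W_{z}^{\ast}\Pi W_{z} - \Pi \|_{1} \leq m(\theta), \qquad z = re^{i\theta}.
\]
\end{prp}

\begin{proof}
The first inequality holds because $\kappa (W_{z}) = \kappa (w)$ by Lemma \ref{lem:kappa}. Set $b_{z} = |C|^{1/2}G_{z}$. Then $b_{z}b_{z}^{\ast}$ is the Poisson integral of a measure with values in the positive trace class operators. By Fatou's theorem, for almost every $\theta$ its matrix entries and its trace converge to those of the density $\Phi (\theta)$ of this measure. The matrix of $\Phi (\theta)$ is a Gram matrix of vectors in a space of dimension $m(\theta)$, so its rank is at most $m(\theta)$.

Suppose $m(\theta) < \infty$, and let $e$ be the range projection of $\Phi (\theta)$. Then $\| b_{z} \|_{2}$ is bounded and $\| (1-e)b_{z} \|_{2} \to 0$ as $r \to 1$. By (\ref{eq:moeb}),
\[ W_{z}^{\ast}\Pi W_{z} - \Pi = b_{z}^{\ast}\,\mathrm{sgn}(C)\,b_{z}. \]
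This operator has norm at most one, and it differs from an operator of rank at most $m(\theta)$ by $o(1)$ in the trace norm. The second inequality follows.
\end{proof}

With Proposition \ref{prp:index}, this shows that the absolutely continuous spectrum of $D$ has multiplicity at least $|\ind (D_{N}^{+})|$ at almost every energy. This holds for every complete metric and every locally bounded potential.

\begin{rmk}
In even dimensions, consider the class $\mathrm{Ind}(\phi , D)$ of \cite{Seto}. By the main theorem of that paper, a unitary representative $w$ with $[\Pi , w]$ of trace class has $\kappa (w) = \pm\ind (T_{\phi})$. So the index of the Toeplitz operator bounds the absolutely continuous multiplicity of every such representative from below.
\end{rmk}

\subsection{Open spin manifolds}

Let $N$ be a closed spin manifold of dimension $n - 1$. Recall from \cite[II.7]{LM} that $\alpha (N)$ is a nonzero multiple of $\hat{A}(N)$ if $n \equiv 1 \bmod 4$. It is $\dim_{\mathbb{C}}\ker D_{N}^{+}$ modulo two if $n \equiv 3 \bmod 8$, and it is zero if $n \equiv 0,4,6,7 \bmod 8$.

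\begin{thm}
\label{thm:open}
Let $M$ be a connected open spin manifold of dimension $n \geq 3$, with $n \not\equiv 2 \bmod 8$.
\begin{itemize}
\item[(i)] If $M$ is partitioned by a compact $N$ with $\alpha (N) \neq 0$, then the Dirac operator of every complete metric has full absolutely continuous spectrum.
\item[(ii)] If there is no such partition, then $M$ has a complete metric whose Dirac operator has no absolutely continuous spectrum.
\end{itemize}
\end{thm}

\begin{proof}[Proof of (i)]
For $n \equiv 1 \bmod 4$ this is Theorem \ref{thm:main}. Let $n \equiv 3 \bmod 8$; compare \cite{BC} for the lattice analogue. The spinor bundle has a parallel antiunitary map $\Theta$ with $\Theta^{2} = -1$ which commutes with $D$. If $w$ is a function of $D$ of modulus one and $[\Pi , w]$ is compact, then $T = \Pi w\Pi$ is a Fredholm operator on the range of $\Pi$ with $\Theta T\Theta^{-1} = T^{\ast}$. The parity of $\dim \ker T$ is locally constant on the space of Fredholm operators with this symmetry \cite{SB}. Denote it by $\kappa_{2}(w)$.

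We show $\kappa_{2}(u) = \alpha (N)$ by Higson's argument \cite{Hig}. The deformation $D_{s}$ of Subsection \ref{sub:gen} commutes with $\Theta$, so we may assume that $D$ is a product near $N$. Modulo compact operators, $\Pi u\Pi$ depends only on the restriction of $D$ to $M^{+}$. So we may replace $M^{-}$ by a half cylinder. The invertible operator $u$ is a compact perturbation of $\Pi u\Pi \oplus (1-\Pi)u(1-\Pi)$, so these two summands have the same parity. Hence we may also replace $M^{+}$ by a half cylinder.

On $\R \times N$ we split off $L^{2}(\R) \otimes \ker D_{N}$. On its complement $D$ is invertible, and $e^{-2\pi iq(D/s)}$ tends to $1$ in norm as $s \to 0$. This part contributes zero. On $L^{2}(\R) \otimes \ker D_{N}^{\pm}$, the operator $\Pi u\Pi$ is a sum of scalar Wiener-Hopf operators of winding number $1$ for one sign and $-1$ for the other. Their kernels have dimension zero in one case and one in the other. Since $\dim \ker D_{N}^{+} = \dim \ker D_{N}^{-}$, we get $\kappa_{2}(u) = \alpha (N)$.

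Now suppose that the absolutely continuous spectrum is not full. Apply Proposition \ref{prp:mult} to $w = u$ at a point with $m(\theta) = 0$. We find $z$ with $\| W_{z}^{\ast}\Pi W_{z} - \Pi \| < 1$. Then $\Pi W_{z}\Pi$ is injective on the range of $\Pi$, and $\alpha (N) = \kappa_{2}(u) = \kappa_{2}(W_{z}) = 0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of (ii)]
We insert a sequence of barriers, in the spirit of Simon and Spencer \cite{SS}. Take an exhaustion of $M$ by compact connected domains $K_{1} \subset \mathrm{int}\,K_{2} \subset \cdots$. We may assume that each component of $M \setminus K_{i}$ has connected boundary. Indeed, we can join its boundary components by arcs and add neighborhoods of these arcs to $K_{i}$. Then each component of $\partial K_{i}$ partitions $M$, so its $\alpha$-invariant vanishes.

A closed connected spin manifold with vanishing $\alpha$-invariant has a metric with invertible Dirac operator \cite{ADH}. Let $h_{i}$ be such a metric on $\partial K_{i}$. Choose a metric on $M$ for which disjoint collars of the $\partial K_{i}$ are isometric to $([-2,2] \times \partial K_{i},\, dt^{2} + s_{i}^{2}h_{i})$. It is complete, because a divergent path crosses infinitely many collars.

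Fix an even, strictly positive Schwartz function $f$ with $\hat{f}$ supported in $[-1,1]$. For example, convolve a nonzero nonnegative even function with this support property with a Gaussian. Let $\varphi_{i}$ be the characteristic function of $[-1,1] \times \partial K_{i}$. By finite propagation speed we may compute on the infinite cylinder, which gives
\[
\| \varphi_{i}f(D) \|_{2}^{2} = \frac{1}{\pi}\sum_{\mu}\int_{\R}f\Bigl(\sqrt{\xi^{2} + \mu^{2}/s_{i}^{2}}\Bigr)^{2}d\xi .
\]
Here $\mu$ runs over the eigenvalues of the Dirac operator of $h_{i}$ on the restricted spinor bundle. All of them are nonzero, so the sum tends to zero with $s_{i}$. Choose $s_{i}$ such that $\| \varphi_{i}f(D) \|_{2} \leq 1/i$.

Let $\psi'$ be a vector whose spectral measure is absolutely continuous with density at most $\Lambda$. Set $\psi = f(D)\psi'$ and $\psi_{t} = e^{-itD}\psi$. Such vectors $\psi$ are dense in the absolutely continuous subspace. By Plancherel's theorem (see \cite[XI.3]{RS}),
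\[
\int_{\R}\| \varphi_{i}\psi_{t} \|^{2}dt \leq 2\pi\Lambda\,\| \varphi_{i}f(D) \|_{2}^{2}.
\]
Let $\chi_{i} : M \to [0,1]$ be a smooth function of compact support, equal to $1$ on $K_{i}$ outside the collar, with $|d\chi_{i}| \leq \varphi_{i}$. Since $\chi_{i}f(D)$ is compact and $e^{-itD}\psi' \to 0$ weakly, we have $\langle \chi_{i}\psi_{t},\psi_{t} \rangle \to 0$ as $t \to \infty$. Therefore
\[
\langle \chi_{i}\psi , \psi \rangle \leq \int_{0}^{\infty}|\langle i[D,\chi_{i}]\psi_{t},\psi_{t} \rangle |\,dt \leq \frac{2\pi\Lambda}{i^{2}} .
\]
The left hand side tends to $\| \psi \|^{2}$ as the index $i$ tends to infinity. Hence $\psi = 0$, and the absolutely continuous subspace is zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADH} B. Ammann, M. Dahl and E. Humbert, \emph{Surgery and harmonic spinors}, Adv. Math. 220 (2009), 523--539.

\bibitem{ABJ} J. Asch, O. Bourget and A. Joye, \emph{On stable quantum currents}, J. Math. Phys. 61 (2020), 092104.

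\bibitem{Ati} M. F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976), 43--72.

\bibitem{BC} A. Bols and C. Cedzich, \emph{Absolutely continuous edge spectrum of topological insulators with an odd time-reversal symmetry}, Lett. Math. Phys. 114 (2024).

\bibitem{BW} A. Bols and A. H. Werner, \emph{Absolutely continuous edge spectrum of Hall insulators on the lattice}, Ann. Henri Poincar\'e 23 (2022), 549--554.

\bibitem{CP} R. W. Carey and J. D. Pincus, \emph{Unitary equivalence modulo the trace class for self-adjoint operators}, Amer. J. Math. 98 (1976), 481--514.

\bibitem{CL} R. Carmona and J. Lacroix, \emph{Spectral theory of random Schr\"odinger operators}, Birkh\"auser, 1990.

\bibitem{Con} A. Connes, \emph{Sur la th\'eorie non commutative de l'int\'egration}, Lecture Notes in Math. 725, Springer, 1979, 19--143.

\bibitem{FK} T. Fack and H. Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. 123 (1986), 269--300.

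\bibitem{FGW} J. Fr\"ohlich, G. M. Graf and J. Walcher, \emph{On the extended nature of edge states of quantum Hall Hamiltonians}, Ann. Henri Poincar\'e 1 (2000), 405--442.

\bibitem{Hig} N. Higson, \emph{A note on the cobordism invariance of the index}, Topology 30 (1991), 439--443.

\bibitem{HK} P. Hochs and T. de Kok, \emph{A partitioned manifold index theorem for noncompact hypersurfaces}, arXiv:2507.16591.

\bibitem{KRS} J. Kellendonk, T. Richter and H. Schulz-Baldes, \emph{Edge current channels and Chern numbers in the integer quantum Hall effect}, Rev. Math. Phys. 14 (2002), 87--119.

\bibitem{LM} H. B. Lawson and M.-L. Michelsohn, \emph{Spin geometry}, Princeton University Press, 1989.

\bibitem{LPV} D. Lenz, N. Peyerimhoff and I. Veseli\'c, \emph{Groupoids, von Neumann algebras and the integrated density of states}, Math. Phys. Anal. Geom. 10 (2007), 1--41.

\bibitem{LSSW} Q. Li, J. Shen, R. Shi and L. Wang, \emph{Perturbations of self-adjoint operators in semifinite von Neumann algebras: Kato-Rosenblum theorem}, J. Funct. Anal. 275 (2018), 259--287.

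\bibitem{MWXYZ} Q. Ma, J. Wang, Z. Xie, G. Yu and B. Zhu, \emph{Positive scalar curvature and higher $\widehat{A}$-genera}, arXiv:2612.11678.

\bibitem{NN} H. B. Nielsen and M. Ninomiya, \emph{The Adler-Bell-Jackiw anomaly and Weyl fermions in a crystal}, Phys. Lett. B 130 (1983), 389--396.

\bibitem{PS} E. Prodan and H. Schulz-Baldes, \emph{Bulk and boundary invariants for complex topological insulators}, Springer, 2016.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics III: Scattering theory}, Academic Press, 1979.

\bibitem{Roe} J. Roe, \emph{Partitioning noncompact manifolds and the dual Toeplitz problem}, Operator algebras and applications, Vol. 1, London Math. Soc. Lecture Note Ser. 135, 1988, 187--228.

\bibitem{SB} H. Schulz-Baldes, \emph{$\Z_{2}$-indices and factorization properties of odd symmetric Fredholm operators}, Doc. Math. 20 (2015), 1481--1500.

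\bibitem{Seto} T. Seto, \emph{Toeplitz operators and the Roe-Higson type index theorem}, arXiv:1405.4852.

\bibitem{Sim} B. Simon, \emph{Absence of ballistic motion}, Comm. Math. Phys. 134 (1990), 209--212.

\bibitem{SS} B. Simon and T. Spencer, \emph{Trace class perturbations and the absence of absolutely continuous spectra}, Comm. Math. Phys. 125 (1989), 113--125.

\bibitem{Voi} D. Voiculescu, \emph{Some results on norm-ideal perturbations of Hilbert space operators}, J. Operator Theory 2 (1979), 3--37.

\bibitem{Zad} M. E. Zadeh, \emph{Index theory and partitioning by enlargeable hypersurfaces}, arXiv:0812.1445.

\end{thebibliography}

\end{document}
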